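\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\bb}{\mathbf b}
\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}

\title{Stability of the Yamabe constant of the sphere in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Aubin's inequality for the Yamabe constant is stable in every dimension, answering a question of Mazurowski and Yao. If a conformal class on a closed simply connected manifold has Yamabe constant within $\delta$ of the round value, its Yamabe metrics are $C\sqrt\delta$-close to round in $H^1$ outside a domain of boundary area $O(\delta^{(n-1)/(n-2)})$. Without any excision, their Green's functions are almost round and their blow-up models are almost Euclidean in the $d_p$ sense. The proof builds spherical coordinates from graphs over a cone and bounds their Hessians through the scalar curvature of the graph metrics.
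\end{abstract}
\maketitle

\section{Introduction and main results}

The Yamabe constant of a conformal class on a closed manifold $M^n$, $n\ge3$, is
\[
Y(M,[g]):=\inf_{g'\in[g]}\Vol(g')^{-\frac{n-2}{n}}\int_M R_{g'}\,dV_{g'} .
\]
Aubin showed that it is at most the value $Y_n$ of the round sphere $(S^n,g_0)$. By his work and Schoen's, equality characterizes the round conformal class \cite{Aubin,Schoen}. We prove that this rigidity is stable.

Stability of minimizers within one fixed class has been studied extensively \cite{BE,ENS,AKRW}, with constants depending on the class. Mazurowski and Yao asked whether a class on $S^3$ of almost maximal Yamabe constant contains an almost round metric \cite[Question~1]{MY}. They proved that its blow-up models are close to $\R^3$ in the $d_p$ sense of Lee, Naber, and Neumayer \cite{LNN}, and obtained local convergence of the conformal factors. They expected an analogue for $n\ge4$, where their use of the Gauss--Bonnet theorem is unavailable. Related recent results include sharp bounds for the Yamabe constants of three-dimensional space forms \cite{Loren,MWYZ} and for the diameter of Yamabe metrics \cite{ALLSW}.

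Our proof rests on the idea by which Wang and Zhang \cite{WZ} extended the Dong--Song stability theorem \cite{DS} to all dimensions. The scalar curvature of a suitably modified graph metric contains the squared Hessian of the graph function. A qualitative positivity theorem, applied after a second deformation, then bounds this Hessian. Here the graphs lie over a cone on $M$, and the Yamabe deficit takes the place of the mass.

A \emph{Yamabe metric} is a minimizer, normalized by $R_g=n(n-1)$. Let $G_g$ be the Green's function of its conformal Laplacian. Put $\mathsf d_g:=(G_g/c_n)^{-1/(n-2)}$, with $c_n$ chosen so that $\mathsf d_{g_0}$ is the chordal distance. The \emph{blow-up model} at $x_0$ is the complete scalar-flat metric $G_g(x_0,\cdot)^{4/(n-2)}g$ on $M\setminus\{x_0\}$. Perelman's entropy \cite{Perelman} is
\[
\mu(g,\tau):=\inf\int\bigl[\tau(4|\nabla\psi|^2+R\psi^2)-\psi^2\log\psi^2\bigr]dV-\tfrac n2\log(4\pi\tau)-n,
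\]
where $\psi$ has compact support and $\|\psi\|_2=1$.

\begin{theorem}\label{thm:main}
Fix $n\ge3$ and $\epsilon>0$. There are $\delta,\tau_0>0$ with the following property. Let $M^n$ be closed and simply connected, and let $g$ be a Yamabe metric with $Y(M,[g])\ge Y_n-\delta$.
\begin{enumerate}
\item There is a smooth map $\pi:M\to S^n$ such that $\pi_*dV_g$ is within Prokhorov distance $\epsilon$ of $dV_{g_0}$ and
\[
\sup_{x,x'\in M}\bigl|\mathsf d_g(x,x')-|\pi(x)-\pi(x')|\bigr|\le\epsilon .
\]
\item $\mu(g,\tau)\ge-\epsilon$ for $0<\tau\le\tau_0$.
\item Every blow-up model has entropy at least $-\epsilon$ for all $\tau>0$.
\end{enumerate}
\end{theorem}

By \cite[Theorem~1.1]{LNN}, complete manifolds of bounded curvature with $R\ge0$ and $\inf_{\tau\le2}\mu\to0$ converge to $\R^n$ in the $d_p$ sense for every large exponent. So (3) gives the conclusion of \cite[Theorem~1]{MY} for blow-up models in every dimension. Some topological hypothesis is needed. Long products $S^1\times S^{n-1}$ have $Y\to Y_n$ \cite{Kobayashi}, and their blow-up models contain almost Schwarzschild necks.

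The next theorem gives a rate.

\begin{theorem}\label{thm:quant}
There are $\delta_0,\theta_0,C>0$, depending only on $n$, with the following property. Let $(M,g)$ be as above, with $0<\delta\le\delta_0$, and let $C\sqrt\delta\le\theta\le\theta_0$. Then there are a compact connected smooth domain $E\subset M$ and an embedding $F:E\to S^n$ such that $h:=g-F^*g_0$ satisfies
\[
\sup_E|h|\le\theta,\qquad \int_E(|h|^2+|\nabla h|^2)\,dV_g\le C\delta,
\]
and
\[
\mathcal H^{n-1}(\partial E)\le C\Bigl(\frac\delta{\theta^2}\Bigr)^{\frac{n-1}{n-2}},\qquad
\Vol(M\setminus E)+\Vol(S^n\setminus F(E))\le C\Bigl(\frac\delta{\theta^2}\Bigr)^{\frac n{n-2}}.
\]
\end{theorem}

The linear dependence on $\delta$ matches the second variation of the Einstein--Hilbert functional at $g_0$. The constants come from compactness arguments and are not explicit.

The proof runs as follows. A \emph{frame} is a conformal metric with approximate spherical coordinates outside a set of small capacity. Very small bubbles are frames. When the deficit is small, the graph argument halves the defect of a frame. Frames can therefore be moved by M\"obius transformations indefinitely without accumulating error, and they sweep out a negatively curved manifold. This manifold is simply connected when $M$ is. That allows us to carry Green's function estimates from small bubbles to all frames, and then to show that every Yamabe metric is a frame.

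\medskip\noindent\textbf{Organization of the paper.}
Section~2 recalls the cube inequality and the curvature of graphs. Section~3 derives the Hessian estimate. Sections~4 and~5 introduce frames and a quadratic form on their cones. Section~6 improves the defect (Proposition~\ref{prop:improve}). Section~7 describes the space of frames, and Section~8 estimates their Green's functions. Section~9 proves the two theorems.

\medskip\noindent\textbf{AI usage.} This manuscript was produced by an AI system and has not been refereed.

\section{Preliminaries}

\subsection{Conformal geometry}
Put
\[
p:=\tfrac{2n}{n-2},\quad s:=\tfrac{n-2}2,\quad a_n:=\tfrac{4(n-1)}{n-2},\quad R_0:=n(n-1),\quad \omega:=\Vol(S^n),
\]
and $L_g:=-a_n\Delta+R_g$. Write $L_0,G_0$ for the round operator and Green's function. Throughout, $Y(M,[g])\ge Y_n-\delta\ge Y_n/2$. If $K^{-1}\le R\le K$ and $\Vol\le2\omega$, the definition of $Y$ and Moser iteration give
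\begin{equation}\label{eq:moser}
\|\varphi\|_p\lesssim\|\varphi\|_{H^1},\qquad L\varphi\le f\ \Longrightarrow\ \sup\varphi\lesssim\|f\|_{L^n},
\end{equation}
with constants depending on $n,K$.

Let $z=z(y,t)\in\mathbb H^{n+1}$ be the point at distance $t$ from the origin in the direction $y\in S^n$. Set $U_z(x):=(\cosh t-\langle x,y\rangle\sinh t)^{-s}$. Then $U_z^{p-2}g_0=\Theta_z^*g_0$ for a M\"obius map $\Theta_z$, and $L_0U_z=R_0U_z^{p-1}$. Up to scaling, these are all the positive extremals of the Sobolev inequality on $S^n$.

\subsection{The cube inequality}
For a measure $\mm=e^{-f}dV_g$, let $P(g,\mm):=R+2\Delta f-|\nabla f|^2$. Then $P(g,w^2\mm)=P(g,\mm)-4w^{-1}\Delta_\mm w$, where $\Delta_\mm:=\Delta-\nabla f\cdot\nabla$. Our positivity theorem is Gromov's cube inequality \cite{Gromov}. Bi and Zhu proved it in all dimensions without a spin assumption, building on \cite{BW}.

\begin{theorem}[{\cite[Theorem~B]{BZ}}]\label{thm:cube}
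Let $(D^m,g,\mm)$ be compact and oriented. Suppose that $\Xi:(D,\partial D)\to([-1,1]^m,\partial[-1,1]^m)$ is smooth, has nonzero degree, and satisfies $|\nabla\Xi_a|\le\Lambda$ for all $a$. Then $\inf_DP\le2\pi^2m\Lambda^2$.
\end{theorem}

This is the case $\lambda=-1$ of their theorem. It concerns $R+2\Delta f-\frac m{m+1}|\nabla f|^2$, which is at least $P$.

\subsection{Graphs}
For a smooth function $u$, put
\[
W:=\sqrt{1+|\nabla u|^2},\quad \varpi:=\frac{\nabla u}W,\quad H:=\operatorname{div}_\mm\varpi,\quad A:=\frac{\nabla^2u}W,\quad \bar g:=g+du^2 .
\]
Thus $\bar g^{-1}=g^{-1}-\varpi\otimes\varpi$. The following is the weighted Schoen--Yau identity \cite{SY}.

\begin{lemma}
With the measure unchanged,
\begin{equation}\label{eq:SY}
P(\bar g,\mm)=P(g,\mm)+H^2+2\langle\varpi,\nabla H\rangle+|A|_{\bar g}^2+|d\log W|_{\bar g}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu$ be the unit normal of the graph, put $\mathcal R:=(\operatorname{Ric}+\nabla^2f)(\nu,\nu)$, and let $\bar\Delta$ be the Laplacian of $(\bar g,e^{-f}dV_{\bar g})$. Vertical translation preserves $H$, so
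\begin{equation}\label{eq:jacobi}
W\bar\Delta W^{-1}+|A|_{\bar g}^2+\mathcal R+\langle\varpi,\nabla H\rangle=0 .
\end{equation}
The Gauss equation gives $P(\bar g,e^{-f}dV_{\bar g})=P-2\mathcal R+H^2-|A|^2_{\bar g}$. Passing to $\mm=W^{-1}e^{-f}dV_{\bar g}$ adds $-2W\bar\Delta W^{-1}+|d\log W|^2_{\bar g}$.
\end{proof}

\begin{lemma}\label{lem:exist}
Let $b>0$ and $k$ be smooth functions. Near any compact domain, $H=bu-k$ has a smooth solution with $|u|\le\sup|k/b|$.
\end{lemma}

\begin{proof}
Embed a neighborhood of the domain in a closed manifold and extend the data without increasing $\sup|k/b|$. The maximum principle bounds $u$. At a maximum of $W$, \eqref{eq:jacobi} gives $b|\nabla u|^2/W\le C$. The continuity method now applies.
\end{proof}

\section{Hessian estimates from graphs}

Let $(N^m,g)$ be oriented, and let $X:N\to\R^m$ be smooth and proper, of nonzero degree. Set
\[
\mathcal P(g,\mm,X):=P(g,\mm)+|X|^2-2\sum_a|\nabla X_a|,\qquad D_\ell:=\{\max_a|X_a|\le2\ell\}.
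\]
The added terms are Gromov's $\mu$-bubble potentials \cite{Gromov}. Note that $\mathcal P=0$ for the identity map of Gaussian space. The term $\kappa u$ below is the capillarity regularization of \cite{SY}. For another combination of graphs with weighted curvature, see \cite{JW}.

\begin{proposition}\label{prop:gauss}
If $|\nabla X_a|\le\Lambda$ on $D_\ell$ for all $a$, then $\inf_{D_\ell}\mathcal P\le C_m\Lambda^2/\ell^2$.
\end{proposition}

\begin{proof}
Fix $\kappa,\tau>0$ and put $g^{(0)}:=g$. Near $D_\ell$, solve $H_a=\kappa u_a-X_a$ in the metric $g^{(a-1)}$, and set $g^{(a)}:=g^{(a-1)}+du_a^2$. These metrics increase, so \eqref{eq:SY} gives
\[
P(g^{(m)},\mm)\ge P(g,\mm)+\sum_a(H_a^2-2|\nabla X_a|_g).
\]
Choose a smooth $T:\R\to[-1,1]$ with $|T'|\le2$ and $T(t)=\operatorname{sgn}t$ for $|t|\ge1$. Put $\Xi_a:=T(\kappa u_a/\tau)+X_a/\ell$. On $\partial D_\ell$, the straight homotopy from $\Xi$ to $X/\ell$ avoids $Q:=[-\frac12,\frac12]^m$. So $\Xi$ has nonzero degree over $Q$.

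On $\Xi^{-1}(Q)$, either $|\kappa u_a|<\tau$, or $u_a$ and $X_a$ have opposite signs. In both cases $H_a^2\ge X_a^2-4\ell\tau$. Also $|d\Xi_a|_{g^{(m)}}\le2\kappa/\tau+\Lambda/\ell$. Truncate and rescale $\Xi$, and apply Theorem~\ref{thm:cube} on a smooth domain between $\Xi^{-1}(Q/2)$ and $\Xi^{-1}(Q)$. Let $\kappa\to0$ and then $\tau\to0$.
\end{proof}

Now assume that $X$ is Lipschitz. Let $V\ge0$ be a smooth function. Suppose that, wherever $V<1$, the matrix $\langle\nabla X_a,\nabla X_b\rangle$ is within $1/10$ of the identity. For compactly supported Lipschitz $\Psi$, put
\[
\qq(\Psi):=\int_N4|\nabla\Psi|^2+\Bigl(R+|X|^2-2\sum_a|\nabla X_a|-V\Bigr)\Psi^2\,dV_g .
\]

\begin{proposition}\label{prop:hessian}
Suppose that $\qq(\Psi)\ge-\sigma\|\Psi\|_2^2$ for all $\Psi$. Then $\sigma\ge0$. If $\sigma>0$, then for every compact $N_0\subset N$ and index $a$ there are $\Psi$ and a function $u$, smooth near $N_0$, such that
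\[
1-C\sigma\le\|\Psi\|_2^2\le1,\qquad \qq(\Psi)\le C\sigma,\qquad |\nabla u|\le3\ \text{on }N_0\cap\{\Psi\ne0\},
\]
and, with $t_b:=\langle\varpi,\nabla X_b\rangle/|\nabla X_b|$,
\[
\int_{N_0}\Psi^2\Bigl(|\nabla^2u|^2+\one_{\{V<1\}}\sum_b(t_b-\tfrac12\delta_{ab})^2\Bigr)dV_g\le C\sigma .
\]
Here $C$ depends only on $m$.
\end{proposition}

\begin{proof}
Fix a small $\tau>0$. A logarithmic cutoff in $|X|$ gives a compactly supported $\theta:N\to[0,\pi/6]$ with $\theta=\pi/6$ on $N_0$ and $(1+|X|)|\nabla\theta|\le\tau$. Let $D$ be a smooth compact domain with $D_\ell$ in its interior, for $\ell$ large.

Smooth the potential of $\qq$ with error $\tau$. Let $\psi$ be its first Dirichlet eigenfunction on a larger domain, with eigenvalue $\lambda\ge-\sigma-\tau$. For $\mm:=\psi^2dV$ we have $\mathcal P(g,\mm,X)=\lambda+V+O(\tau)$ on $D$.

Use Lemma~\ref{lem:exist} to solve
\[
H=-X_a\sin\theta+S\cos\theta,\qquad S:=\tau u .
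\]
Set $\bar X_a:=X_a\cos\theta+S\sin\theta$ and $\bar X_b:=X_b$ for $b\ne a$. Then $H^2+\bar X_a^2=X_a^2+S^2$. The terms containing $d\theta$ in $dH$ and $d\bar X_a$ cost at most $S^2+C\tau$. Since $\langle\varpi,\nabla u\rangle\ge0$ and $|du|_{\bar g}\le1$, the terms containing $du$ cost at most $C\tau$. Moreover, $|dX_b|_{\bar g}=|\nabla X_b|\sqrt{1-t_b^2}$, where $t_b:=0$ if $\nabla X_b=0$. Use \eqref{eq:SY} and the inequality
\[
2\bigl(1-t\sin\vartheta-\sqrt{1-t^2}\cos\vartheta\bigr)\ge(t-\sin\vartheta)^2
\]
with $\vartheta=\theta$ for $b=a$ and $\vartheta=0$ otherwise. This gives
\[
\mathcal P(\bar g,\mm,\bar X)\ge\lambda+\Gamma-C\tau,\qquad
\Gamma:=V+|A|^2_{\bar g}+\sum_b|\nabla X_b|(t_b-\delta_{ab}\sin\theta)^2 .
\]

We have $\bar X=X$ outside $\supp\theta$. Both $S$ and the $\bar g$-Lipschitz constant of $\bar X$ are bounded independently of $\ell$. Let $w$ be the first Dirichlet eigenfunction on $D$ of $-4\Delta_{\bar g,\mm}$ plus a smoothing of $\mathcal P(\bar g,\mm,\bar X)$, normalized by $\int w^2d\mm=1$. Proposition~\ref{prop:gauss}, applied to $(\bar g,w^2\mm,\bar X)$, bounds its eigenvalue by $C\tau$ once $\ell$ is large. Therefore
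\begin{equation}\label{eq:gain}
\int\bigl(4|dw|_{\bar g}^2+\Gamma w^2\bigr)d\mm\le-\lambda+C\tau\le\sigma+C\tau .
\end{equation}
Letting $\tau\to0$ proves $\sigma\ge0$.

If $\sigma>0$, take $\tau\ll\sigma$. Where $W\ge2$ and $V<1$, we have $\sum t_b^2\ge0.6$, whereas $\sin^2\theta\le1/4$. So $\Gamma\ge c>0$ on all of $\{W\ge2\}$. Let $\beta$ be a function of $W$ equal to one for $W\le2$ and zero for $W\ge3$. On its support $g$ and $\bar g$ are comparable, and $|\nabla\beta|\lesssim|A|_{\bar g}$. Thus \eqref{eq:gain} bounds $\int|\nabla(\beta w)|_g^2d\mm$ and $\int(1-\beta^2)w^2d\mm$ by $C\sigma$. It also gives $\lambda\le C\tau$. Take $\Psi:=\beta w\psi$.
\end{proof}

\section{Almost round frames}

Fix a small $\eta=\eta(n)>0$. An \emph{$(\eps,K)$-frame} on a closed connected oriented conformal manifold consists of a metric $g$ in the class, a Lipschitz function $q:M\to[0,\eta]$, and a smooth map $F:\Omega\to S^n$, where $\Omega:=\{q<\eta\}$. We require that $h:=g-F^*g_0$ satisfies $|h|\le q$ on $\Omega$, that $K^{-1}\le R\le K$ and $\Vol(M)\le\frac32\omega$, and that
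\[
\int_M\bigl((R-R_0)^2+q^2+|\nabla q|^2\bigr)+\int_\Omega|\nabla h|^2\le\eps^2 .
\]
For $K=R_0+1$ we speak of an \emph{$\eps$-frame}. We extend $F$ by a constant outside $\Omega$.

In Sections~4--6 we consider sequences of frames on varying manifolds, with $K$ fixed and $\eps\to0$. We suppress the index and pass to subsequences freely. Functions $f\ge0$ are \emph{negligible} if $\int f\varphi^2\le o(1)\|\varphi\|^2_{H^1}$ uniformly in $\varphi$. This holds if $f\to0$ in weak $L^{n/2}$. Indeed, \eqref{eq:moser} applied to dyadic truncations gives $\sum_k4^k\Vol\{|\varphi|>2^k\}^{2/p}\lesssim\|\varphi\|_{H^1}^2$.

\subsection{Cutoffs and compactness}

\begin{lemma}\label{lem:cutoff}
There are a closed set $B$ and a smooth $\chi:M\to[0,1]$, compactly supported in $\Omega$ and equal to one off $B$, such that
\[
\Vol(B)+\int|\nabla\chi|=o(\eps^2),\qquad\int|\nabla\chi|^2=o(1).
\]
The functions $|\nabla\chi|^2$ and $\one_{\supp\chi}|\nabla h|^2$ are negligible.
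\end{lemma}

\begin{proof}
Put $f:=\one_{\{q\le\eta/2\}}|\nabla h|^2$. There is a smooth $\zeta>0$ with
\[
(1-\Delta)\zeta\ge f,\qquad \zeta\ge\tfrac12\text{ on }\{q\ge\eta/2\},\qquad\int\zeta\lesssim\eps^2 .
\]
To construct it, take the equilibrium potential of $\{q\ge\eta/3\}$ for $1-\Delta$. Its integral is the capacity of that set, which is $O(\|q\|^2_{H^1})$. Smooth it briefly by the semigroup of $\Delta-1$. Then add $(1-\Delta)^{-1}$ of a smooth positive majorant of $f$ with integral $O(\eps^2)$.

Testing with $\varphi^2/\zeta$ and with $\min(\zeta,t)$ gives
\[
\int\bigl(|\nabla\log\zeta|^2+f/\zeta\bigr)\varphi^2\lesssim\|\varphi\|_{H^1}^2,\qquad\|\min(\zeta,t)\|^2_{H^1}\lesssim t\eps^2 .
\]
Hence $\Vol\{\zeta\ge t\}\lesssim(\eps^2/t)^{n/(n-2)}$. Put $\tau:=1/\log(1/\eps)$ and $B:=\{\zeta\ge\tau\}$. Let $\chi$ be a logarithmic cutoff in $\zeta$, equal to one for $\zeta\le\tau$ and zero for $\zeta\ge\sqrt\tau$. Then $|\nabla\chi|\lesssim|\nabla\log\zeta|/|\log\tau|$, and all assertions follow.
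\end{proof}

\begin{lemma}\label{lem:rellich}
There is $M^\circ\subset M\setminus B$ on which $F$ is injective, with
\[
\Vol(M\setminus M^\circ)+\Vol(S^n\setminus F(M^\circ))=o(\eps^2).
\]
Points of $F(M^\circ)$ have no other preimage in $\supp\chi$. Identify $M^\circ$ with its image. If $\varphi$ is bounded in $H^1(M)$, a subsequence converges to some $\varphi_\infty\in H^1(S^n)$: the functions $\one_{M^\circ}\varphi$ converge in $L^r$ for $r<p$, and $\one_{M^\circ}\nabla\varphi$ converges weakly in $L^2$. In particular, $M$ satisfies a uniform Poincar\'e inequality.
\end{lemma}

\begin{proof}
The map $F$ is locally bi-Lipschitz on $\Omega$. Put $F_\#(\chi\varphi)(y):=\sum_{F(x)=y}\chi\varphi(x)$. Then $\|\nabla F_\#(\chi\varphi)\|_1\lesssim\|\nabla(\chi\varphi)\|_1$. The function $F_\#\chi$ is integer valued outside $F(B\cap\supp\chi)$. By the Poincar\'e inequality on $S^n$, it is within $o(\eps^2)$ of an integer in $L^1$. Its integral is $\Vol(M)+O(\eps)$, and $c\le\Vol(M)\le\frac32\omega$ by \eqref{eq:moser}. So the integer is one.

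Let $M^\circ$ be the preimage in $\supp\chi$ of $\{F_\#\chi=1\}\setminus F(B\cap\supp\chi)$. For $\varphi$ bounded in $H^1$, the functions $F_\#(\chi\varphi)$ are bounded in $W^{1,1}$. Their gradients are bounded in $L^2$ up to an error tending to zero in $L^1$. Rellich's theorem and \eqref{eq:moser} give the convergence. The Poincar\'e inequality follows by contradiction.
\end{proof}

Weak equations pass to the limit by testing with $\chi\,\Phi\circ F$ for $\Phi\in C^\infty(S^n)$. Since $|\nabla\chi|^2$ is negligible and $|h|\le q$, the tensor $\chi h/\eps$ is bounded in $H^1$. Let $k_\infty\in H^1(S^n)$ be its limit, and let $\rho$ be the weak $L^2$ limit of $(R-R_0)/\eps$.

Let $D$ be the round connection. For a metric $\gamma$ near $g_0$ and a compactly supported test function $\varphi$,
\begin{equation}\label{eq:firstorder}
\int\varphi R_\gamma\,dV_\gamma=\int\bigl[\varphi\,\mathcal A(\gamma,D\gamma)+\langle D\varphi,\mathcal Z(\gamma,D\gamma)\rangle\bigr]dV_{g_0}.
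\end{equation}
Here $\mathcal Z$ is linear in $D\gamma$, and $\mathcal A$ is a function of $\gamma$ plus a quadratic form in $D\gamma$. All coefficients are smooth in $\gamma$. Taking $\varphi=\chi\,\Phi\circ F$ shows that $\rho=R'_{g_0}(k_\infty)$, the linearized scalar curvature.

\subsection{Changes of frame}
Fix a smooth $\chi_1$ that equals one on $\{q\le\eta/4\}$ and vanishes on $\{q\ge\eta/2\}$, with $\|\nabla\chi_1\|_2\lesssim\eps$.

\begin{lemma}\label{lem:mobius}
Let $z$ lie in a fixed compact set. Put $\tilde U:=1+\chi_1(U_z\circ F-1)$ and solve $Lv=R_0\tilde U^{p-1}$. Then $\|v-\tilde U\|_{H^1}\lesssim\eps$, and $v^{p-2}g$ carries a $(C\eps,K')$-frame. The constants depend only on $n$, $K$, and the compact set.
\end{lemma}

\begin{proof}
Test the round equation for $U_z\circ F$ with $\chi_1\varphi$, and subtract it from the weak form of $L\tilde U$. This gives
\[
|\langle L(v-\tilde U),\varphi\rangle|\lesssim\int(q+|\nabla\chi_1|+|R-R_0|)(|\varphi|+|\nabla\varphi|),
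\]
and hence the first claim. By the maximum principle, $c\le v\le C$. The new scalar curvature is $R_0(\tilde U/v)^{p-1}$, and the new volume tends to $\omega$. Use the map $\Theta_z\circ F$ and the function $\min\{\eta,C(q+|v-\tilde U|)\}$, with $C$ large.
\end{proof}

Call a sequence of frames \emph{normalized} if $R\to R_0$ uniformly, $\|R-R_0\|_2=o(\eps)$, and $k_\infty$ is trace free and divergence free (TT).

\begin{lemma}\label{lem:normalize}
Every sequence can be replaced by a normalized sequence of $C\eps$-frames with metrics $v^{p-2}g$, where $\|v-1\|_\infty\lesssim\eps^{2/n}$. If $R\equiv R_0$, one can take $v=1$.
\end{lemma}

\begin{proof}
Write $k_\infty=k^{TT}+\mathcal L_Zg_0+\phi g_0$ with $Z\in H^2$ and $\phi\in H^1$. Then $\rho=-(n-1)(\Delta+n)\phi$. For smooth $\phi_1$ and $Z_1$, solve
\[
Lv=R_0\bigl(1+(p-1)\eps\chi\,\phi_1\circ F\bigr).
\]
Then \eqref{eq:moser} bounds $\|v-1\|_\infty$. The functions $(v-1)/\eps$ are bounded in $H^1$, and their limit solves $L_0v_1=R_0(p-1)\phi_1-\rho$.

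Use the metric $v^{p-2}g$, compose $F$ with the time $\eps$ flow of $Z_1$, and replace $q$ by
\[
\min\bigl\{\eta,C\bigl(q+|v-1|+\eps\chi_1|\mathcal L_{Z_1}g_0|\circ F+\eps\bigr)\bigr\}.
\]
The new defect is at most $C(1+\|\phi_1\|_2+\|Z_1\|_{H^2}+o(1))\eps$. The new limit tensor is $k_\infty+(p-2)v_1g_0-\mathcal L_{Z_1}g_0$. The new $(R-R_0)/\eps$ converges strongly in $L^2$ to $R_0(p-1)(\phi_1-v_1)$.

For $\phi_1=-\phi/(p-2)$, the limit equation gives $v_1=\phi_1$. Let $\phi_1$ tend to this function in $L^2$, let $Z_1\to Z$ in $H^2$, and take a diagonal sequence. If $R\equiv R_0$, then $\phi g_0=-\frac12\mathcal L_{\nabla\phi}g_0$ can be absorbed in the Lie derivative, and we take $\phi_1=0$.
\end{proof}

\section{The quadratic form on the cone}

Consider a normalized sequence and a fixed smooth TT tensor $k$ on $S^n$. Set
\[
g^k:=g-\eps\chi F^*k,\qquad \E(g):=\int_M\bigl(R_g-(n-1)(n-2)\bigr)dV_g-2(n-1)\omega .
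\]
The round metric is a critical point of $\E$ with value zero. On TT tensors, the quadratic term of $\E$ is $\E_2(k)=-\frac14\int(|Dk|^2+2|k|^2)$; see \cite[Chapter~4]{Besse}.

\begin{lemma}\label{lem:expand}
Uniformly in $\varphi$,
\[
\Bigl|\int(R_{g^k}-R_0)\varphi\,dV_{g^k}\Bigr|\le o(\eps)\|\varphi\|_{H^1},\quad
\Bigl|\int(R_{g^k}-R_0)\varphi^2dV_{g^k}\Bigr|\le o(1)\|\varphi\|^2_{H^1}.
\]
Moreover, $\E(g^k)-\E(g)=\eps^2\bigl(\E_2(k_\infty-k)-\E_2(k_\infty)\bigr)+o(\eps^2)$.
\end{lemma}

\begin{proof}
The first two bounds hold for $k=0$. Put $e:=\one_{\supp\chi}(|\nabla\chi|+|\nabla h|+|h|+\eps)$. Then $\|e\|_2\to0$ and $e^2$ is negligible. Subtract \eqref{eq:firstorder} for $g$ from the same formula for $g^k$. The term linearized at $g_0$ vanishes, apart from a derivative of $\chi$, because $k$ is TT. What remains is bounded by $C\eps\int[(e+e^2)|\varphi|+e|\nabla\varphi|]$. Cauchy--Schwarz gives the first bound, and replacing $\varphi$ by $\varphi^2$ gives the second.

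For $\varphi=1$, expand $\mathcal A$ and the volume form to second order. The linear term is a multiple of $\operatorname{tr}k=0$. The terms containing $\nabla\chi$ and the cubic terms contribute at most
\[
C\eps\int_{\supp\chi}\bigl((|\nabla h|+\eps)|\nabla\chi|+\eps|\nabla\chi|^2+|h|^2+|\nabla h|^2+\eps^2\bigr)=o(\eps^2).
\]
The remaining terms are linear in $h/\eps$ or independent of it, so they converge by Lemma~\ref{lem:rellich}.
\end{proof}

\begin{lemma}\label{lem:extend}
There is a smooth $\hat F:M\to S^n$ of degree $\pm1$, equal to $F$ off $B$, with $|d\hat F|\lesssim1+b$. Here $b\ge0$ vanishes off $B$, $\int b=o(\eps^2)$, and $b^2$ is negligible.
\end{lemma}

\begin{proof}
Let $\nu:=F_*(\one_{B\cap\supp\chi}dV)$. By the maximal inequality, there is $y\in F(M^\circ)$ with $\nu(B_r(y))\le o(\eps^2)r^n$ for all $r$. Put
\[
\hat F:=\exp_{-y}\bigl(\chi\exp_{-y}^{-1}F\bigr),\qquad b:=|\nabla\chi|+\one_{B\cap\supp\chi}|F-y|^{-1}.
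\]
The first formula means $\hat F=F$ off $B$ and $\hat F=-y$ off $\supp\chi$. The point $y$ has exactly one preimage, and it is regular. The second term of $b$ has integral $o(\eps^2)$, and its square tends to zero in weak $L^{n/2}$.
\end{proof}

We open the vertex of the cone into a cylinder. For small $r_0$, choose a smooth $\alpha>0$ with $0\le\alpha'\le1$, $\alpha(t)=t$ for $t\ge r_0$, and $\alpha$ constant for $t\le0$. Let $\beta(t)$ increase from $0$ to $1$ on $[0,r_0]$ with $|\beta'|\le2/r_0$, and fix $e_0\in S^n$. Set
\[
N:=(\R\times M,\ dt^2+\alpha^2g^k),\qquad X:=t\bigl(\beta\hat F+(1-\beta)e_0\bigr).
\]
Then $X$ is proper, of degree $\pm1$, and Lipschitz uniformly in $r_0$. Choose a neighborhood $B'$ of $B$ with volume $o(\eps^2)$. Let $V:N\to[0,1]$ be smooth, equal to one on $\{t\le r_0\}\cup(\R\times B)$, and supported in $\{t<2r_0\}\cup(\R\times B')$. For small $\eta$, these data satisfy the hypotheses preceding Proposition~\ref{prop:hessian}.

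Integrals over $\R\times M$ now use $dt\,dV_{g^k}$. Put
\[
\|\varphi\|_*^2:=\iint\varphi_t^2+\alpha^{-2}(|\nabla\varphi|^2+\varphi^2)+t^2\varphi^2,\qquad\varphi_0:=c_0t_+^{n/2}e^{-t^2/4},
\]
with $c_0$ chosen so that $\|\varphi_0\|_2=1$. The norm $\|\varphi\|_*^2$ controls $\iint(1+\alpha^2)\varphi^2$.

\begin{proposition}\label{prop:coercive}
If $r_0$ is small enough for each member of the sequence, then for $\varphi=\kappa\varphi_0+\varphi^\perp$ with $\varphi^\perp\perp\varphi_0$,
\[
\qq(\alpha^{-n/2}\varphi)\ge\kappa^2\,\frac{\E(g^k)-C\eps^2\|k_\infty-k\|_2^2-o(\eps^2)}{(n-1)\Vol(g^k)}+c\|\varphi^\perp\|_*^2 .
\]
The constants $C,c>0$ are independent of $k$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Split the form.} The warped product formula and integration by parts in $t$ give
\[
\int_N4|\nabla\Psi|^2+R_N\Psi^2=\iint4\varphi_t^2+\alpha^{-2}\bigl(4|\nabla\varphi|^2+(R_{g^k}-n\alpha'^2)\varphi^2\bigr)
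\]
for $\Psi=\alpha^{-n/2}\varphi$. Put $I:=2\sum_a\bigl((\hat F_a^2+|\nabla\hat F_a|^2)^{1/2}-1\bigr)+\one_{B'}$. Then $\qq\ge\qq_0+\qq_1$, where
\begin{align*}
\qq_0&:=\iint4\varphi_t^2+\frac{4|\nabla\varphi|^2+n(n-2)\varphi^2}{\alpha^2}+\bigl(t^2-2(n+1)-C'\one_{\{t\le2r_0\}}\bigr)\varphi^2,\\
\qq_1&:=\iint\bigl(\alpha^{-2}(R_{g^k}-R_0)-I\bigr)\varphi^2 .
\end{align*}
The constant $C'$ depends on the frame but not on $r_0$. Its term is $O(C'r_0^2)\|\varphi\|_*^2$.

\textbf{Step 2. The model form.} On $(0,\infty)$, the operator $-4\partial_t^2+n(n-2)t^{-2}+t^2-2(n+1)$ has spectrum $\{0,8,16,\dots\}$ and ground state $\varphi_0$. As $r_0\to0$, it follows that $\qq_0(\varphi_0,\cdot)\to0$ in the dual norm, and that $\qq_0(\varphi^\perp)\ge c\|\varphi^\perp\|_*^2$. For the first claim, the error is bounded by $C\int_0^{2r_0}(t^{-2}+C')t^{n/2}\|\varphi(t)\|_2\,dt$. For the second, split off the mean over $M$ and use the uniform Poincar\'e inequality. This leaves a one-dimensional problem, in which $\|\cdot\|_*$-bounded sequences subconverge in $L^2$ to functions supported in $t\ge0$.

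\textbf{Step 3. The perturbation.} Put $h^k:=g^k-F^*g_0$. Then
\[
w^2:=\int_{M\setminus B}|h^k|^2=\eps^2\|k_\infty-k\|_2^2+o(\eps^2).
\]
We have $|I|\lesssim\one_{M\setminus B}|h^k|+I'$, where $I':=\one_{B'}+b$. The squares of both terms are negligible. If $f^2$ is negligible, then
\[
\iint f\varphi^2\le\Bigl(\iint\alpha^{-2}f^2\varphi^2\Bigr)^{1/2}\Bigl(\iint\alpha^2\varphi^2\Bigr)^{1/2}\le o(1)\|\varphi\|_*^2 .
\]
Also $\int I'=o(\eps^2)$, so Cauchy--Schwarz gives $\iint I'\varphi_0|\varphi|\le o(\eps)\|\varphi\|_*$. Together with Lemma~\ref{lem:expand}, these bounds yield
\[
|\qq_1(\varphi)|\le o(1)\|\varphi\|_*^2,\qquad|\qq_1(\varphi_0,\varphi)|\le(Cw+o(\eps))\|\varphi\|_* .
\]

\textbf{Step 4. The leading term.} Let $J$ be the Jacobian of $F$ with respect to $g^k$. Off $B'$,
\[
I\le|dF|^2-n\le2(J-1)+C|h^k|^2 .
\]
Lemma~\ref{lem:rellich} gives $\int_{M\setminus B'}J\,dV_{g^k}=\omega+o(\eps^2)$. Therefore $\int I\le2(\omega-\Vol(g^k))+Cw^2+o(\eps^2)$. Since $\iint t^{-2}\varphi_0^2=1/(n-1)$,
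\[
(n-1)\Vol(g^k)\,\qq_1(\varphi_0)\ge\E(g^k)-Cw^2-o(\eps^2).
\]
Combine the steps and absorb the cross term.
\end{proof}

\section{Improvement of the defect}

\begin{proposition}\label{prop:improve}
For each $K$ there is $\eps_0>0$ with the following property. If $g$ carries an $(\eps,K)$-frame with $\eps\le\eps_0$ and $\delta\le\eps_0\eps^2$, then some $v^{p-2}g$ with $\|v-1\|_\infty\le\eps^{1/n}$ carries an $\eps/2$-frame. If $R_g\equiv R_0$, one can take $v=1$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\eps\to0$ and $\delta=o(\eps^2)$. Normalize it by Lemma~\ref{lem:normalize}. We construct frames of defect $o(\eps)$ for the normalized metrics.

\textbf{Step 1. The limit tensor vanishes.} Since $k_\infty$ is trace free, Lemma~\ref{lem:rellich} gives $\Vol(g)=\omega+o(\eps)$. The inequality $\int R\ge(Y_n-\delta)\Vol(g)^{2/p}$ then yields
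\begin{equation}\label{eq:lower}
\E(g)\ge-C\delta-C(\Vol(g)-\omega)^2=-o(\eps^2).
\end{equation}
By Proposition~\ref{prop:hessian}, $\qq$ has no positive lower bound. Thus Proposition~\ref{prop:coercive} forces $\E(g^k)\le C\eps^2\|k_\infty-k\|_2^2+o(\eps^2)$. With Lemma~\ref{lem:expand} and \eqref{eq:lower}, this gives
\[
\E_2(k_\infty-k)-\E_2(k_\infty)\le C\|k_\infty-k\|_2^2 .
\]
Let $k\to k_\infty$ in $H^1$ through smooth TT tensors. Then $\E_2(k_\infty)\ge0$, so $k_\infty=0$. In particular $\int_{M\setminus B}|h|^2=o(\eps^2)$.

\textbf{Step 2. Graph coordinates.} Take $k=0$. Now $\qq\ge-\sigma\kappa^2+c\|\varphi^\perp\|_*^2$ for some positive $\sigma=o(\eps^2)$. Apply Proposition~\ref{prop:hessian} on $N_0:=[1,2]\times M$ for each of the $n+1$ indices. Write the resulting functions as $u_a$ and $\Psi_a=\alpha^{-n/2}(\kappa_a\varphi_0+\varphi_a^\perp)$. Then $\kappa_a^2\to1$ and $\|\varphi_a^\perp\|_*=o(\eps)$. Put
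\[
\xi:=\max_a\frac{|\varphi_a^\perp|}{|\kappa_a|\varphi_0},\qquad\mathcal G_{ab}:=3\langle\nabla^Nu_a,\nabla^Nu_b\rangle .
\]
On $\{\xi<1/2\}\cap N_0$, each $|\Psi_a|$ is bounded below and each $\nabla^Nu_a$ is bounded. Where also $V<1$,
\[
|\sqrt3\,\nabla^Nu_a-\nabla^NX_a|\lesssim\sum_b|t_b-\tfrac12\delta_{ab}|+|h| .
\]
Thus, on some slice $\{t=t_*\}$ with $t_*\in[1,2]$,
\begin{equation}\label{eq:slice}
\|\xi\|_{H^1(M)}^2+\int_{\{\xi<1/2\}}\Bigl(\sum_a|\nabla_N^2u_a|^2+|\mathcal G-\mathrm{Id}|^2\Bigr)=o(\eps^2).
\end{equation}

\textbf{Step 3. The new frame.} On this slice, add a constant to $u_a$ so that $f_a:=u_a-t\partial_tu_a$ has median zero. For a tangent vector $e$, we have $e(f_a)=-t\nabla_N^2u_a(e,\partial_t)$. Apply the Poincar\'e inequality to $\min\{(f_a)_\pm,(\frac12-\xi)_+\}$. By \eqref{eq:slice}, these functions have $H^1$ norm $o(\eps)$. Define
\[
\Phi_a:=\sqrt3\,u_a/t_*,\qquad Q:=|\mathcal G-\mathrm{Id}|+\sum_a|f_a|+\xi,\qquad q':=\min\{\eta,C_1Q\},
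\]
with $C_1=C_1(n)$ large. Then $\|q'\|_{H^1}=o(\eps)$. On $\{q'<\eta\}$,
\[
\Phi_a\Phi_b+\langle\nabla\Phi_a,\nabla\Phi_b\rangle_g=\delta_{ab}+O(Q),\qquad\nabla^2\Phi_a+\Phi_ag=O(|\nabla_N^2u_a|+Q).
\]
The first identity says that the square matrix with columns $\Phi,\nabla_1\Phi,\dots,\nabla_n\Phi$ is almost orthogonal. So $F':=\Phi/|\Phi|$ satisfies $|g-F'^*g_0|\le q'$. The second then gives $|\nabla(F'^*g_0)|\lesssim\sum_a|\nabla_N^2u_a|+Q$. Hence $(g,q',F')$ is an $o(\eps)$-frame, a contradiction.
\end{proof}

\section{The space of frames}

From now on $M$ is simply connected. Fix a background metric $g_*$ in the class, with Green's function $G$. Let $\eps_*$ be small, assume $\delta\le\eps_*^3$, and let $\X$ be the set of $\eps_*$-frames. For $\bb\in\X$, write
\[
g_\bb=u_\bb^{p-2}g_*,\qquad G_\bb(x,x')=\frac{G(x,x')}{u_\bb(x)u_\bb(x')} .
\]
The symbol $o(1)$ now refers to $\eps_*\to0$, uniformly in $M$ and the frames. We verify such statements along sequences.

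A sequence $v$ is a \emph{lift} of $\Phi\in C^\infty(S^n)$ if $L_{g_\bb}v$ is uniformly bounded and converges to $L_0\Phi$ in measure. For example, one can solve $L_{g_\bb}v=\chi(L_0\Phi)\circ F$. The computation in Lemma~\ref{lem:mobius} shows that every lift satisfies $v-\chi\,\Phi\circ F\to0$ in $H^1$.

\begin{lemma}\label{lem:moves}
\textup{(a)} For $\bb\in\X$ and $z$ in a fixed compact set, there is $\bb_z\in\X$ such that $u_{\bb_z}/u_\bb$ is a lift of $U_z$.

\textup{(b)} Let $v^{p-2}g_\bb$ be a Yamabe metric or the metric of a frame in $\X$. Unless $v\to0$ in measure, a subsequence of $v$ is a lift of some $U_z$.
\end{lemma}

\begin{proof}
For (a), apply Lemma~\ref{lem:mobius}, followed by Proposition~\ref{prop:improve} a bounded number of times.

In (b), $\int vLv\to R_0\omega$ and $\int v^p\to\omega$. Let $v_\infty\ne0$ be the limit from Lemma~\ref{lem:rellich}, and put $m:=\|v_\infty\|_p^p/\omega$. Subtract $\chi\,\Phi\circ F$ from $v$, where $\Phi$ is smooth and $H^1$-close to $v_\infty$. Apply the Brezis--Lieb lemma, and then the Sobolev inequalities on $S^n$ and $M$ to the two pieces. This gives $1\ge m^{2/p}+(1-m)^{2/p}$. So $m=1$, the convergence is strong in $L^p$, and $v_\infty$ is an extremal $U_z$. We have $Lv=R'v^{p-1}$, where $R'$ is the bounded scalar curvature of the new metric. Since $v^{p-2}$ is equi-integrable in $L^{n/2}$, Moser iteration bounds $v$. Thus $v$ is a lift.
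\end{proof}

\begin{lemma}\label{lem:bubbles}
Fix $(M,g_*)$. For $x_0\in M$ and small $r$ there is a frame $\bb(x_0,r)\in\X$ with the following properties as $r\to0$, uniformly in $x_0$.

First, $r^{-s}u_\bb$ converges locally uniformly on $M\setminus\{x_0\}$ to a multiple of $G(x_0,\cdot)$. Second, let $\pi$ be the inverse stereographic projection of the normal coordinates divided by $r$, extended by the pole. Then $F_\bb-\pi\to0$ in measure, and $G_\bb(x,x')-G_0(\pi x,\pi x')\to0$ uniformly on pairs with $|\pi x-\pi x'|$ bounded below.
\end{lemma}

\begin{proof}
Let $\varrho^{2-n}$ be the multiple of $G(x_0,\cdot)$ asymptotic to $d(x_0,\cdot)^{2-n}$. Choose a smooth $w$ whose ratio to $(2r)^s(r^2+\varrho^2)^{-s}$ tends to one uniformly. Solve $L_{g_*}u=R_0w^{p-1}$. Green's representation gives $u/w\to1$ uniformly. Indeed, at distance $O(r)$ from $x_0$ this is the Euclidean equation for the bubble. At distance much larger than $r$, the source acts as a point mass at $x_0$.

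Hence $u^{p-2}g_*$ has $R\to R_0$ uniformly, and it converges in $C^1$ to the round metric on each rescaled ball $\{d\le Tr\}$. On this ball take $F=\pi$. Let $q$ be a small constant on $\{d\le Tr/2\}$, increasing to $\eta$ at $d=Tr$. The squared defect is at most $CT^{2-n}$ plus a term that can be made arbitrarily small with $r$. Let $T\to\infty$ slowly. The last assertion follows from $u/w\to1$ and the asymptotics of $G$ on the diagonal.
\end{proof}

As in \cite{BCG}, we use the Hilbert space $\mathcal H$ of half-densities. Put
\[
e(\bb):=dV_{g_\bb}^{1/2},\qquad\iota_\bb(z):=(U_z\circ F_\bb)^{p/2}e(\bb).
\]
For the round frame, $\iota_\bb$ is a homothetic embedding of $\mathbb H^{n+1}$. Scale the inner product so that it is isometric. Choose a smooth $\tilde d^{\,2}$ on $M\times M$ that equals $d^2$ near the diagonal and is positive off it. Define the \emph{collar} by
\[
\iota(x,r):=\bigl(2r/(r^2+\tilde d^{\,2}(x,\cdot))\bigr)^{n/2}dV_{g_*}^{1/2}.
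\]

\begin{proposition}\label{prop:sigma}
For small $\eps_*$ there is a complete submanifold $\Sigma^{n+1}\subset\mathcal H$ with sectional curvature $-1+o(1)$ and the following properties.
\begin{enumerate}
\item On each fixed ball, $\iota_\bb$ is $o(1)$-close in $C^3$ to a local parametrization of $\Sigma$.
\item $\Sigma$ contains $\iota(M\times(0,r_*))$ as an open subset, for some $r_*>0$ depending on $M$.
\item The component $\Sigma_0$ containing the collar is simply connected, and $\Sigma_0\setminus\iota(M\times(0,r))$ is compact for all small $r$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:rellich}, the kernel $\langle\iota_\bb(z),\iota_\bb(z')\rangle$ converges smoothly to the round kernel. So, on a ball of dimensional radius $100r_1$ about $e(\bb)$, the image under $\iota_\bb$ of the unit ball is a graph $S_\bb$ over an $(n+1)$-plane. All its derivatives are bounded, and its curvature is $-1+o(1)$. By Lemma~\ref{lem:moves}, $S_\bb$ and $e(\X)$ are $o(1)$-close there in the Hausdorff sense. By interpolation, overlapping graphs are $o(1)$-close in every $C^k$.

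As $r\to0$, the rescaled kernel of $\iota$ also converges smoothly to the round kernel, written in half-space coordinates. Moreover, $e(\bb(x,r))-\iota(x,r)\to0$. So for small $r$ the collar is an embedded submanifold with the same properties. Near that part of the collar, we use it in place of $S_\bb$.

We glue the graphs as in \cite{FMN}. Take a maximal $r_1$-separated subset $\{e(\bb_i)\}$ of $e(\X)$. It has bounded local multiplicity, so there is a subordinate partition of unity $\vartheta_i$ near $e(\X)$ with bounded derivatives. Let $\Pi_i$ be the nearest point projection to $S_{\bb_i}$, and let $T_i(w)$ be the orthogonal projection onto its tangent plane at $\Pi_i(w)$. Let $T$ be the spectral projection of $\sum\vartheta_iT_i$ for the eigenvalues near one. Within distance $r_1/2$ of $e(\X)$, define $\Sigma$ by
\[
(1-T(w))\Bigl(w-\sum_i\vartheta_i(w)\Pi_i(w)\Bigr)=0 .
\]
Near $e(\bb_i)$, this equation is an $o(1)$ perturbation in every $C^k$ of $w=\Pi_i(w)$. By the implicit function theorem, $\Sigma$ is there a graph $o(1)$-close to $S_{\bb_i}$. It equals the collar wherever all nearby graphs do. This proves completeness, the curvature estimate, (1), and (2).

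For small $r$, the hypersurface $\iota(M\times\{r\})$ has principal curvatures close to those of a horosphere. Hence $\Sigma_0\setminus\iota(M\times(0,r))$ has strictly convex boundary. Its preimage in the universal cover is connected, so it is a convex subset of a Hadamard manifold. Since $M$ is simply connected, each boundary component of the preimage is a copy of $M$. Radial projection from an interior point is an injective local diffeomorphism from this boundary to the unit sphere. One compact component already covers the sphere. So there is only one component, the convex set is compact, and the covering is trivial.
\end{proof}

We discard from $\X$ the frames that are not near $\Sigma_0$. What remains contains the frames of Lemma~\ref{lem:bubbles} and is closed under $\bb\mapsto\bb_z$. We identify each frame with its nearest point in $\Sigma_0$.

\section{Green's functions}

The exceptional set of a frame could a priori contain handles joining distant points of $S^n$. We now rule out their effect on the Green's function.

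Consider a sequence of frames and points $x$, and put $G_x:=G_\bb(x,\cdot)$. By \eqref{eq:moser} and duality, $G_x$ is bounded in $L^{n/(n-1)}$. Each truncation $\min(G_x,k)$ is a supersolution bounded in $H^1$. Also $\int RG_x=1$. Thus a subsequence converges in $L^1$ to $w_x=\int G_0(\cdot,y)\,d\nu_x(y)$ for a probability measure $\nu_x$ on $S^n$. For every lift $v$ of $\Phi$,
\begin{equation}\label{eq:value}
v(x)=\int G_x\,Lv\longrightarrow\int\Phi\,d\nu_x .
\end{equation}

Let $C(y,r)$ denote the open spherical cap of radius $r$. Fix $D_0$ so that $U_{z(y,t)}\le\frac18\max U_{z(y,t)}$ outside $C(y,\pi/8)$ for $t\ge D_0$. Choose $r_2<\pi/16$ so that, for $t\in[D_0,D_0+1]$, the function $U_{z(y,t)}/\max U_{z(y,t)}$ oscillates by less than $1/8$ on caps of radius $2r_2$. Let $K_0$ be one plus the maximum of $G_0$ on pairs at distance at least $r_2/2$.

An \emph{arrow} is a pair $(\bb,\bb^+)$ of frames whose distance in $\Sigma_0$ lies in $[D_0,D_0+1]$. Let $\varsigma$ be $u_{\bb^+}/u_\bb$ divided by its maximum. By Lemma~\ref{lem:moves} and \eqref{eq:value}, $\varsigma$ is a lift of some $U_{z(y,t)}/\max U_{z(y,t)}$. We call $y$ the direction of the arrow. The arrow is \emph{tame} if
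\[
|\varsigma(x)-\varsigma(x')|\ge\tfrac14\quad\Longrightarrow\quad G_\bb(x,x')\le K_0 .
\]
For $D>0$, put $\mathbf a(y,D):=(\bb_{z(y,D)},\bb_{z(y,D+D_0+1/2)})$. In the coordinates of $\bb$, its function $\varsigma$ converges strongly in $H^1$ to a smooth $\Phi$. Here $\Phi(y)=1$, and $0<\Phi\le1/8$ outside $C(y,\beta)$, where $\beta:=C_ne^{-D}$. By \eqref{eq:value}, $\varsigma(x)$ converges to an average of $\Phi$ over $\supp\nu_x$.

\begin{lemma}\label{lem:local}
Along a sequence of frames, suppose that $\mathbf a(y,D)$ is tame for all $y$ in an open set $O$. Let $y_1\in O\cap\supp\nu_x$.
\begin{enumerate}
\item $\supp\nu_x\subset C(y_1,\beta)$.
\item If $r>20\beta$, $C(y_1,r)\subset O$, and $\supp\nu_{x'}$ misses $C(y_1,r)$, then
\[
G_\bb(x,x')\to\iint G_0\,d\nu_x\,d\nu_{x'}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Use the arrow $\mathbf a(y_1,D)$, and let $a:=\lim\varsigma(x)$. Tameness gives $G_x\le K_1:=2K_0e^{2sD}$ on $\{|\varsigma-\varsigma(x)|\ge1/4\}$. Let $\Phi_1$ be smooth and supported in $\{|\Phi-a|>1/4\}$. Choose a smooth $\kappa$ that vanishes near $[a-\frac14,a+\frac14]$ and equals one on $\Phi(\supp\Phi_1)$. The test function $\kappa(\varsigma)\chi\,\Phi_1\circ F$ vanishes at $x$ and converges strongly to $\Phi_1$. On its support, $G_x$ equals a fixed truncation. Passing to the limit in $LG_x=\delta_x$ gives $\int\Phi_1\,d\nu_x=0$.

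So $|\Phi-a|\le1/4$ on $\supp\nu_x$. Since $\Phi(y_1)=1$, we get $a\ge3/4$, and (1) follows. Tameness also shows that
\begin{equation}\label{eq:crude}
\supp\nu_{x'}\cap C(y_1,\beta)=\varnothing\quad\Longrightarrow\quad\limsup G_\bb(x,x')\le K_1 .
\end{equation}

For (2), let $v$ lift a function with values in $[0,1]$ that is one on $C(y_1,r/4)$ and zero outside $C(y_1,r/2)$. Put $\varphi:=\kappa(v)$, where now $\kappa=0$ below $1/3$ and $\kappa=1$ above $2/3$. Then $\varphi=1$ near $x$ and $\varphi=0$ near $x'$, so
\[
G_\bb(x,x')=a_n\int\langle G_{x'}\nabla G_x-G_x\nabla G_{x'},\nabla\varphi\rangle .
\]
Take any points $x''$ with $v(x'')\in[\frac13,\frac23]$. By (1) and \eqref{eq:value}, $\nu_{x''}$ is supported in a cap $C(y_2,\beta)$ with $y_2\in\supp\nu_{x''}$ and $r/4-\beta\le d(y_1,y_2)\le r/2$. This cap misses the supports of $\nu_x$ and $\nu_{x'}$. By \eqref{eq:crude} applied at $x''$, both $G_x$ and $G_{x'}$ are bounded on $\supp\nabla\varphi$. We may replace them there by truncations, which converge weakly in $H^1$. Since $\nabla\varphi$ converges strongly, the integral tends to the same expression in $w_x$ and $w_{x'}$. That expression equals $\iint G_0\,d\nu_x\,d\nu_{x'}$.
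\end{proof}

\begin{proposition}\label{prop:green}
For each $\bb\in\X$ there is a smooth $\pi_\bb:M\to S^n$, with $\pi_\bb-F_\bb=o(1)$ in measure, such that uniformly in $x,x'$,
\[
(G_\bb(x,x')/c_n)^{-\frac1{n-2}}=|\pi_\bb(x)-\pi_\bb(x')|+o(1).
\]
Every lift $v$ of $\Phi$ satisfies $v=\Phi\circ\pi_\bb+o(1)$ uniformly.
\end{proposition}

\begin{proof}
Fix $D$ large, with $20\beta<r_2$. If $(\bb,\bb^+)$ has direction $y$, call the arrows $\mathbf a(y',D)$ with $y'\in C(y,\pi/4)$ its \emph{children}.

\textbf{Step 1. An arrow with tame children is tame.} If this failed for arbitrarily small $\eps_*$, we would obtain points with $\varsigma(x)\ge\varsigma(x')+1/4$ and $G_\bb(x,x')>K_0$. By \eqref{eq:value}, $\supp\nu_x$ contains a point $y_1\in C(y,\pi/8)$. By Lemma~\ref{lem:local}(1), it lies in $C(y_1,\beta)$. If $\supp\nu_{x'}$ met $C(y_1,r_2)$, it would lie in $C(y_1,2r_2)$. The choice of $r_2$ and \eqref{eq:value} exclude this. Now Lemma~\ref{lem:local}(2) gives $\lim G_\bb(x,x')\le K_0-1$, a contradiction.

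\textbf{Step 2. Every arrow is tame.} An arrow far enough out in the collar is tame. Indeed, compare it with a nearby frame $\bb(x_0,r)$ using Lemma~\ref{lem:moves}(b). By Lemma~\ref{lem:bubbles}, the limit measures are Dirac masses and the Green's function converges to $G_0$ on separated pairs. The choice of $K_0$ then applies.

By Step~1, an arrow that is not tame starts an infinite chain of children, none of them tame. Their base points form a broken geodesic in $\Sigma_0$ with segments of length $D+o(1)$ and turning angles at most $\pi/4+o(1)$. Since $\Sigma_0$ is simply connected with curvature near $-1$, and $D$ is large, this path leaves every compact set. By Proposition~\ref{prop:sigma}(3), it goes arbitrarily far out in the collar. This is a contradiction.

\textbf{Step 3. Conclusion.} Along any sequence, Lemma~\ref{lem:local} now applies with $O=S^n$ and every $D$. So each $\nu_x$ is a Dirac mass $\delta_y$, and $G_\bb(x,x')\to G_0(y,y')$ when $y\ne y'$.

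For $y=y'$, choose a smooth $\Phi<w_{x'}$ with $\Phi(y)$ as large as we wish, and let $v$ be a lift. The function $f:=(v-G_{x'})_+$ satisfies $Lf\le C\one_{\{f>0\}}$, and $\Vol\{f>0\}\to0$. By \eqref{eq:moser}, $\sup f\to0$. So $\liminf G_\bb(x,x')\ge\Phi(y)$, and $G_\bb(x,x')\to\infty$.

Finally, lift the coordinate functions of $S^n\subset\R^{n+1}$. By \eqref{eq:value}, the resulting map has norm $1+o(1)$. Let $\pi_\bb$ be its normalization.
\end{proof}

\section{Yamabe metrics}

\subsection{Locating a frame}

\begin{lemma}\label{lem:center}
Let $u>0$ be smooth, let $x\ne x_0$, and suppose that $u/G(x_0,\cdot)\le\Lambda u(x)/G(x_0,x)$ on $M$. Then there is $\bb\in\X$ such that $v:=u/u_\bb$ satisfies
\[
c\le v(x)\le1,\qquad v\le C\Lambda\,G_\bb(x_0,\cdot),\qquad|\pi_\bb(x)-\pi_\bb(x_0)|\ge c .
\]
\end{lemma}

\begin{proof}
Small bubbles at $x$ satisfy the constraint $u_\bb(x)\ge u(x)$. Under this constraint $u_\bb(x_0)$ is bounded, because $G_\bb\ge c$. Choose $\bb$ so that $u_\bb(x_0)$ exceeds $0.9$ times the supremum. Put $z:=z(\pi_\bb(x_0),1)$. By Proposition~\ref{prop:green}, passing to $\bb_z$ multiplies $u_\bb(x_0)$ by $e^s+o(1)>1.5$. So $\bb_z$ violates the constraint, that is,
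\[
U_z(\pi_\bb(x))+o(1)<v(x)\le1 .
\]
This gives the first and third assertions. The second follows from $v\le\Lambda v(x)G_\bb(x_0,\cdot)/G_\bb(x_0,x)$.
\end{proof}

\begin{proposition}\label{prop:yamabe}
Let $g=u^{p-2}g_*$ be a Yamabe metric. Then $u/u_\bb=1+o(1)$ uniformly for some $\bb\in\X$. If $\delta>0$ is small, $g$ itself carries a $C\sqrt\delta$-frame.
\end{proposition}

\begin{proof}
Fix $x_0$, let $x$ maximize $u/G(x_0,\cdot)$, and apply Lemma~\ref{lem:center}. Let $O$ be the set where $|\pi_\bb-\pi_\bb(x)|<c/2$. By Proposition~\ref{prop:green}, $v$ is bounded on $O$ and $G_x$ is bounded off $O$. We have $Lv=R_0v^{p-1}$, and hence $\int v^{p-1}\lesssim\int v$. Therefore
\[
c\le v(x)=R_0\int G_xv^{p-1}\lesssim\|\one_Ov^{p-1}\|_{L^n}+\int v^{p-1}\lesssim\Bigl(\int v\Bigr)^{1/n}+\int v .
\]
As $v$ is bounded in $L^p$, it does not tend to zero in measure. By Lemma~\ref{lem:moves}(b), it is a lift of some $U_z$. Replace $\bb$ by $\bb_z$. Then $v\to1$ uniformly and in $H^1$.

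The map $F_\bb$ and the function $\min\{\eta,C(q_\bb+|v-1|)\}$ now make $g$ an $o(1)$-frame. Since $R_g\equiv R_0$, Proposition~\ref{prop:improve} halves the defect without changing $g$, as long as $\eps^2\ge\delta/\eps_0$.
\end{proof}

\subsection{Extraction of the round region}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
We follow the extraction in \cite[Section~8]{WZ}. Take the frame of Proposition~\ref{prop:yamabe}, and put $\Lambda:=\delta/\theta^2$, which is small. Approximate $q$ within $\theta/8$ by a smooth $\tilde q$ with $\|\tilde q\|^2_{H^1}\lesssim\delta$. By \eqref{eq:moser}, $\Vol\{\tilde q\ge\theta/4\}\lesssim\Lambda^{n/(n-2)}$. Coarea and Cauchy--Schwarz give a regular value $t\in(\theta/4,\theta/2)$ such that $D:=\{\tilde q\le t\}$ has boundary area at most
\[
\mathsf A:=C\Lambda^{(n-1)/(n-2)}.
\]
The multiplicity $m$ of $F|_D$ has total variation $O(\mathsf A)$, and its integral is close to $\omega$. Hence $\|m-1\|_{n/(n-1)}\lesssim\mathsf A$.

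Cover $F(\partial D)$ by small balls and smooth their union, as in \cite[Lemma~8.1]{WZ}. This gives a neighborhood with smooth boundary of area $O(\mathsf A)$ and arbitrarily small volume. By the isoperimetric inequality, one component $E'$ of its closed complement has $\Vol(S^n\setminus E')\lesssim\mathsf A^{n/(n-1)}$. The multiplicity is constant on $E'$, so it equals one. Put $E:=D\cap F^{-1}(E')$. Then $F:E\to E'$ is a diffeomorphism, $\partial E$ has area $O(\mathsf A)$, and
\[
\Vol(D\setminus E)\lesssim\int_{S^n\setminus E'}m\lesssim\mathsf A^{n/(n-1)} .
\]
The bounds on $h$ are part of the definition of a frame.
\end{proof}

\subsection{Entropy}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Propositions~\ref{prop:green} and~\ref{prop:yamabe} and Lemma~\ref{lem:rellich}. We prove (2) both for Yamabe metrics and for the metrics of all frames in $\X$. This implies (3). Indeed, by Lemma~\ref{lem:bubbles}, rescalings of $g_{\bb(x_0,r)}$ converge locally uniformly to the blow-up model, and their scalar curvatures tend to zero. So each compactly supported test function at any scale $\tau$ is a limit of test functions at scales below $\tau_0$.

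Suppose that $\mu(g,\tau)\le-\epsilon$ along a sequence with $\eps_*\to0$ and $\tau\to0$. Write $\hat g:=g/\tau=u^{p-2}g_*$, so that $0<\hat R\to0$ uniformly. There is a positive minimizer $\psi$ \cite{Rothaus}, with $\|\psi\|_2=1$ and
\begin{equation}\label{eq:EL}
-4\hat\Delta\psi+\hat R\psi-\psi\log\psi^2=\lambda\psi,\qquad\lambda:=\mu(g,\tau)+\tfrac n2\log4\pi+n .
\end{equation}
The Sobolev inequality bounds $\lambda$ and $\|\nabla\psi\|_2$, and Moser iteration bounds $\psi$. At a maximum point $x$, \eqref{eq:EL} gives $\psi(x)\ge c$.

By the Green's function estimate for $g$, there is $x_0$ with $G_g(x_0,x)\le C$, while $G_g(x_0,\cdot)\ge c$ everywhere. So Lemma~\ref{lem:center} applies with $\Lambda\le C$. In the resulting frame $Lv=\hat Rv^{p-1}$, and this source has bounded total mass. Let $y_0:=\lim\pi_\bb(x_0)$. Where $\pi_\bb$ stays away from $y_0$, the function $v$ is bounded and the source tends to zero. By Green's representation and Proposition~\ref{prop:green}, on these sets
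\[
v-m\,G_0(y_0,\pi_\bb(\cdot))\to0\quad\text{uniformly},
\]
for some $m>0$. The metric $(mG_0(y_0,\cdot))^{p-2}g_0$ is that of $\R^n$. Localize with functions of lifts and apply Lemma~\ref{lem:rellich}. We obtain a bounded limit $\psi_\infty\in H^1(\R^n)$ that solves the limit of \eqref{eq:EL}, with $\|\psi_\infty\|_2\le1$.

We claim that $\psi_\infty\ne0$. Choose a cutoff $\varphi$ as in Lemma~\ref{lem:local}, equal to one where $\pi_\bb$ is near $\pi_\bb(x)$ and zero where $\pi_\bb$ is near $y_0$. For $f:=v\psi$,
\[
f(x)=\int\varphi G_xLf+a_n\int\langle f\nabla G_x-G_x\nabla f,\nabla\varphi\rangle .
\]
Suppose that $\psi_\infty=0$. On $\supp\varphi$, the functions $f$ and $Lf=v^{p-1}L_{\hat g}\psi$ are then bounded and tend to zero in measure, and $\nabla f$ tends weakly to zero. On $\supp\nabla\varphi$, the function $G_x$ is bounded and has bounded energy. Since $\nabla\varphi$ converges strongly, $f(x)\to0$. This contradicts $v(x)\psi(x)\ge c$.

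Finally, test the limit equation with $\psi_\infty$, using cutoffs at infinity. The Euclidean entropy functional of $\psi_\infty/\|\psi_\infty\|_2$ at $\tau=1$ equals
\[
\lim\mu(g,\tau)+\log\|\psi_\infty\|_2^2\le-\epsilon .
\]
This contradicts the logarithmic Sobolev inequality \cite{Gross}, and the theorem follows.
\end{proof}

\end{document}
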